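\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{{\bf d}}
\newcommand{\nn}{{\bf n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ot}{\otimes}
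\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Adm}{\operatorname{Adm}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\Lus}{\operatorname{Lus}}

\begin{document}
\title{Finite Dimensional Representations of Quantized Multiplicative Quiver Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q$ be a quiver without loops, and let $A^\xi_\dd(Q)$ be Jordan's quantization of its multiplicative quiver variety, with $q$ generic. We classify the finite dimensional irreducible representations of $A^\xi_\dd(Q)$. More generally, we show that the category of equivariant $\cD_q$-modules with finite multiplicities is a direct sum of categories built from Lusztig's perverse sheaves. These sheaves live on a second quiver, whose real roots are the real roots $\beta$ of $Q$ with $\xi^\beta\in q^{2\ZZ}$. As an application, we count the finite dimensional irreducibles of framed quivers by a weight multiplicity. This is the multiplicative analog of the conjecture of Etingof and Bezrukavnikov--Losev, and it holds in finite, affine and wild type alike.
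\end{abstract}

\section{Introduction}

Let us recall that for generic $q$, the finite dimensional representations of a quantum group $U_q(\g)$ are those of $U(\g)$, up to finitely many sign twists. Quivers provide a large family of analogous pairs of algebras. The role of $U(\g)$ is played by a quantized Nakajima quiver variety, and that of $U_q(\g)$ by the quantized multiplicative quiver variety $A^\xi_\dd(Q)$ of Jordan \cite{J}. For suitable $Q$ the latter is a spherical double affine Hecke algebra \cite{W1,W2}, and for star-shaped $Q$ it quantizes a character variety of a punctured sphere. In this paper we determine its finite dimensional representations. They too are governed by an additive theory, but for a different quiver. The comparison passes through the limit $q\to1$ three times:
\begin{equation}\label{plan}
\xymatrix@C=14pt@R=32pt{
\Adm_{\xi}(Q)\ar@{~>}[d]_{q\to1} & \Adm_{q^{2\lambda}}(Q_c)\ar@{~>}[dl]^{q\to1}\ar[rrr]^-{\textrm{monodromy}}&&&\Adm_{e^{2\pi i\lambda}q^{2\lambda}}(Q_c)\ar@{~>}[d]^{q\to1}\\
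\Add_\lambda(Q_c)&&&&\Lus(Q_\xi)}
\end{equation}
The top row consists of categories of $\cD_q$-modules, and the bottom row of categories of $D$-modules. We will show that every arrow is an equivalence.

Let $Q=(I,E)$ be a quiver without loops, with symmetric Cartan form $(\,,)$ on $\ZZ^I$. For a dimension vector $\dd$, let $\Mat_\dd(Q)$ be the space of representations, and let $\GG^\dd=\prod_iGL_{d_i}$. We work over the field $\KK$ of Puiseux series in $\hbar$, we set $q=e^\hbar$, and we take moment parameters of the form
\begin{equation}\label{param}\xi_i=c_i\,q^{2r_i},\qquad c_i\in\CC^\times,\ r_i\in\QQ.\end{equation}
Our statements about numbers and dimensions of representations do not depend on the algebraically closed ground field. They therefore also hold over $\CC$, for any $q$ transcendental over $\QQ(c)$.

The algebra $A^\xi_\dd(Q)$ is the Hamiltonian reduction of an algebra $\cD_q$ of $q$-difference operators on $\Mat_\dd(Q)$. Its finite dimensional modules are the invariants in \emph{admissible} $\cD_q$-modules. These are the finitely generated modules which are equivariant with parameter $\xi$, and which contain each irreducible representation of the quantum group with finite multiplicity. We denote their category by $\Adm_\xi(Q,\dd)$. Writing $\xi^\beta=\prod\xi_i^{\beta_i}$, we set
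$$\Delta_\xi:=\{\textrm{real roots }\beta\textrm{ of }Q \textrm{ such that }\xi^\beta\in q^{2\ZZ}\}.$$
Let $\Pi_\xi$ be the set of simple roots of $\Delta_\xi$. Let $Q_\xi$ be the quiver with vertex set $\Pi_\xi$ and with $-(\beta,\beta')$ edges joining $\beta\neq\beta'$, oriented arbitrarily. For $\nn\in\NN^{\Pi_\xi}$, we write $\nn\vdash\dd$ if $\sum n_\beta\beta=\dd$. In this case the decompositions $\CC^{d_i}=\bigoplus_\beta\CC^{\beta_i}\ot\CC^{n_\beta}$ embed $\GG^\nn$ in $\GG^\dd$.

Finally, let $\Lus(Q_\xi,\nn)$ be the category of equivariant $D$-modules of finite length on $\Mat_\nn(Q_\xi)$, over $\KK$, whose composition factors correspond to Lusztig's simple perverse sheaves \cite{Lu}. Its simple objects $L_b$ are indexed by the canonical basis vectors $b$ of weight $\nn$ for the Kac--Moody algebra $\g(Q_\xi)$.

\subsection{Outline of results}

Our main result is the following.

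\begin{theorem}\label{main}
There is an equivalence of abelian categories,
$$\Adm_\xi(Q,\dd)\ \simeq\ \bigoplus_{\nn\vdash\dd}\Lus(Q_\xi,\nn),\qquad M\mapsto (M_\nn).$$
Moreover, there are characters $\chi_\nn$ of $\GG^\nn$ such that, for each finite dimensional $\GG^\dd$-module $V$ and its $q$-deformation $V_q$,
$$\dim\Hom_{U_q}(V_q,M)=\sum_{\nn\vdash\dd}\dim\Hom_{\GG^\nn}(V\ot\chi_\nn,M_\nn).$$
\end{theorem}

\begin{corollary}\label{classif}
The algebra $A^\xi_\dd(Q)$ has finitely many finite dimensional irreducible representations. They are indexed by the pairs $(\nn,b)$, with $\nn\vdash\dd$ and $b$ of weight $\nn$, such that $\chi_\nn$ occurs in $L_b$. The dimension of the representation is the multiplicity of $\chi_\nn$. In particular, there are none unless $\dd$ is a sum of positive roots in $\Delta_\xi$.
\end{corollary}

For framed quivers we obtain a closed formula. Given $w\in\NN^I$, let $\widetilde Q$ be obtained from $Q$ by adding a vertex $\infty$, joined to each $i$ by $w_i$ edges. Let $A^\xi_{\dd,w}$ be the algebra attached to $\widetilde Q$, with dimension vector $(\dd,1)$ and parameter $(\xi,\xi^{-\dd})$. Let $L_\omega$ be the irreducible $\g(Q)$-module of highest weight $\omega=\sum w_i\omega_i$. Let $\fa\subset\g(Q)$ be generated by the Cartan subalgebra and the root spaces for $\Delta_\xi$, and let $L_\omega^\fa\subset L_\omega$ be the $\fa$-submodule generated by all the extremal weight vectors.

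\begin{theorem}\label{count}
For all sufficiently large integers $N$, the number of finite dimensional irreducible representations of $A^{q^{2N}\xi}_{\dd,w}$ is
$$\dim L^\fa_\omega\big[\,\omega-\textstyle\sum_i d_i\alpha_i\,\big].$$
\end{theorem}

Theorem \ref{count} is modeled on a conjecture of Bezrukavnikov and Losev for quantized Nakajima varieties, which generalizes one of Etingof. There the roots $\Delta_\xi$ are replaced by the real roots integral for an additive parameter. That conjecture is proven for finite and affine $Q$ in \cite{BL,Lo3}; we do not use it. On the multiplicative side, finite dimensional representations have been classified for particular double affine Hecke algebras, see for instance \cite{OS,VV}, and constructed by monodromy for generalized ones \cite{EGO}. For general $Q$ we know of no earlier classification, nor of a finiteness result. The multiplicative answer is richer than the additive one, since the group $\CC^\times q^\QQ/q^{2\ZZ}$ has the torsion of an elliptic curve; see Example \ref{E8}.

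In Section \ref{sec:int}, we show that admissible modules have no poles at $q=1$. This is the main difficulty, as there is no grading which controls the size of the operators. We use the fact that a root of unity of large prime order $\ell$ is $\ell$-adically close to $1$. At such a root of unity, the central character of our module is a sum of rigid representations of a multiplicative preprojective algebra, and these are integral. The input here is the quantum Frobenius of Ganev, Jordan and Safronov \cite{GJS}, together with the middle convolution of Crawley-Boevey and Shaw \cite{CBS}.

In Section \ref{sec:deg}, we construct the arrows labelled $q\to1$ in \eqref{plan}. We linearize the quantum moment map, in the spirit of Drinfeld \cite{Dr} and Alekseev \cite{A}, and then pass to a slice, in the spirit of Losev \cite{Lo2}. The result is an additive problem for the quiver $Q_c$, with a rational parameter $\lambda$.

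In Section \ref{sec:mon}, we observe that the multiplicative theory is algebraic in $q^2$, so that we may replace $q^{2\lambda}$ by another branch. Degenerating from that branch leaves an additive problem with integral parameter. We solve it in Section \ref{sec:lus}, by an argument with Poisson traces drawn from Etingof and Schedler \cite{ES}. The theorems are deduced in Section \ref{sec:fin}.

\subsection{Future directions}

We expect Theorem \ref{main} to hold for every $q\in\CC^\times$ which is not a root of unity, and for every $\xi$. Our proof does not reach this generality, as it needs to specialize $q$ to $1$ while $\xi$ stays finite and non-zero. It would also be interesting to find exactly which shifts $N$ are allowed in Theorem \ref{count}, and to construct the equivalence directly, without the discontinuous field automorphism of Section \ref{sec:mon}.

\section{Preliminaries}

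We abbreviate $G=\GG^\dd$, $\g=\operatorname{Lie}G$, $R=\Mat_\dd(Q)$ and $W=T^*R$. We set $p(\beta)=1-\frac12(\beta,\beta)$. The letter $\cR$ denotes $\CC[[\hbar^{1/k}]]$, where $k$ may be increased whenever necessary.

\subsection{Root subsystems}\label{roots}

Let $\phi$ be a homomorphism from $\ZZ^I$ to an abelian group, and let $\Delta$ be the set of real roots in its kernel. A positive root $\beta\in\Delta$ is \emph{simple} if the reflection $s_\beta$ permutes the other positive roots in $\Delta$. The set $\Pi$ of simple roots may be infinite or linearly dependent. Distinct simple roots pair non-positively, so they define a quiver. The map $\ZZ^\Pi\to\ZZ^I$ preserves the forms, and takes the positive real roots of this quiver bijectively to the positive roots in $\Delta$; see \cite{Dy} and \cite[Chapter 5]{MP}.

The construction can therefore be done in stages. For $\xi$ as in \eqref{param}, we have
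\begin{equation}\label{stages}
Q_\xi=(Q_c)_{e^{2\pi i\lambda}},\qquad\textrm{where }\lambda_\beta:=r\cdot\beta\textrm{ for }\beta\in\Pi_c.
\end{equation}

\begin{lemma}\label{simple}
A positive root $\beta\in\Delta$ is simple if and only if it is not a sum of two or more positive roots, real or imaginary, in $\ker\phi$.
\end{lemma}
\begin{proof}
Both conditions hold if $\beta$ is a coordinate vector. Otherwise choose $i$ with $(\beta,\alpha_i)>0$. If $\alpha_i\in\ker\phi$, both conditions fail, because $s_\beta\alpha_i<0$ and $\beta=s_i\beta+(\beta,\alpha_i)\alpha_i$. If not, then $s_i$ identifies the positive roots in $\ker\phi$ with those in $\ker(\phi\circ s_i)$, and we conclude by induction on the height.
\end{proof}

\subsection{Multiplicative preprojective algebras}

A point of $W$ is a collection of matrices $(a_e,b_e)_{e\in E}$. Let $W^\circ\subset W$ be the locus where all the $1+a_eb_e$ are invertible. The group-valued moment map $\mu:W^\circ\to G$ is, at each vertex, an ordered product of the matrices $1+a_eb_e$ and $(1+b_ea_e)^{-1}$. It is the moment map of a quasi-Hamiltonian structure \cite{VdB}.

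For $c\in(\CC^\times)^I$, the points of $\mu^{-1}(c)$ are the representations of the multiplicative preprojective algebra $\Lambda^c(Q)$, and closed orbits correspond to semisimple representations. Call a simple representation of dimension $\beta$ \emph{rigid} if $p(\beta)=0$. By \cite[Theorems 1.7 and 1.9]{CBS} and Lemma \ref{simple}, there is exactly one rigid simple representation in each dimension $\beta\in\Pi_c$, and there are no others. Each is obtained from a one dimensional representation by a sequence of reflection functors.

\begin{lemma}\label{rigid}
Let $O$ be a valuation ring of $\CC$, and let $x\in W^\circ$ have closed orbit. Suppose that the brackets of all pairs of invariant functions vanish at $x$, and that the eigenvalues of $\mu(x)$ lie in $O^\times$. Then the orbit of $x$ contains a point of $W^\circ(O)$.
\end{lemma}
\begin{proof}
The point $x$ is a semisimple representation of the localized path algebra. The bracket of two trace functions is the trace of an element which does not depend on the dimension vector \cite{VdB}. By the Chinese remainder theorem, we may alter an element of the algebra so that it vanishes to second order on all but one of the simple summands of $x$, without changing it to second order on that one. Hence the hypothesis holds for each summand, and we may assume that $x$ is simple.

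Let $C$ be the conjugacy class of $\mu(x)$. The symplectic leaf through $x$ is open in $\mu^{-1}(C)/\!/G$ \cite{AKM}, and has dimension $2p(\dd)+\dim C$. This number is therefore zero. We now encode $C$ by attaching a leg to each vertex, as in \cite{CBS}: the spaces along the leg at $i$ are the images of the successive partial products of the minimal polynomial of $\mu_i(x)$. This extends $x$ to a simple representation of a multiplicative preprojective algebra, whose parameters $\eta_j$ are monomials in the eigenvalues of $\mu(x)$. For its dimension vector $\beta$ we have $2p(\beta)=2p(\dd)+\dim C=0$, so it is rigid.

It remains to see that a reflection functor preserves the existence of an $O$-lattice which is stable under all the $a_e$, $b_e$ and $(1+a_eb_e)^{-1}$. The isomorphisms which change the orientation or the order of the edges are words in these operators, so we may reflect at a sink $j$. The arrows at $j$ combine into maps $\iota:V_j\to V_+$ and $\pi:V_+\to V_j$, with $\pi\iota=\eta_j-1$. The reflection replaces $V_j$ by $\ker\pi$, replaces $\iota$ by the inclusion, and replaces $\pi$ by $\eta_j^{-1}(\iota\pi-\eta_j+1)$. The individual arrows are recovered by multiplying by the new matrices $(1+a_eb_e)^{-1}$, whose determinants differ from the old ones by powers of $\eta_j$. Since $\eta_j\in O^\times$, the intersection of $\ker\pi$ with the lattice in $V_+$ is a lattice as required.
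\end{proof}

\subsection{The algebra $\cD_q$ and its moment map}

We recall what we need from \cite{J}. We write $\cD$ for $\cD_q(\Mat_\dd(Q))$, with generators the entries of the matrices $A_e$ and $B_e:=(q-q^{-1})D_e$. It is the braided tensor product of edge algebras $\cD(e)$. If $e$ goes from $i$ to $j$, the relations of $\cD(e)$ are the images of morphisms of the two shapes
\begin{equation}\label{edge}
\sigma_i-\sigma_j,\qquad \sigma_i-\sigma_j^{-1}-(q-q^{-1})\ev\boxtimes\ev,
\end{equation}
where $\sigma_i$ is a braiding between copies of the defining representation at $i$ or of its dual. The algebra $\cD$ is filtered by degree. It is free over $\ZZ[q^{\pm1}]$ on the ordered monomials, and it specializes to $\ZZ[W]$ at $q=1$. It carries an action $\rhd$ of Lusztig's form of $U=U_q(\g)$. We denote by $V$ both a $G$-module and its $q$-deformation.

Let $\delta$ be the product of the $q$-determinants of all the matrices $1+A_eB_e$ and $1+B_eA_e$. It is invariant, and it $q$-commutes with the generators. We set $\cD^\circ=\cD[\delta^{-1}]$. Over $\cR$ or $\KK$, this algebra is left and right Noetherian, as one sees by reducing graded ideals of $\gr\cD$ modulo $\hbar$.

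Let $U'\subset U$ be the reflection equation algebra, generated by the entries of the matrices $L_i$ and the inverses of their $q$-determinants. It is a left coideal subalgebra, and it deforms $\cO(G)$. The quantum moment map $\mu_q:U'\to\cD^\circ$ deforms $\mu$, and satisfies
\begin{equation}\label{mom}
\mu_q(l)\,y=(l_{(1)}\rhd y)\,\mu_q(l_{(2)}).
\end{equation}
The matrices $\mu_q(L_i)$ act on the vector $1$ of the polynomial representation $\cO_q(R)$ by even powers of $q$. We divide by these scalars, which only shifts the parameters $\xi_i$ by elements of $q^{2\ZZ}$. We let $\mu^\xi$ be the homomorphism $L_i\mapsto\xi_i^{-1}\mu_q(L_i)$, which also satisfies \eqref{mom}. With $\epsilon$ the counit of $U'$, we have
$$A^\xi_\dd(Q)=P^U,\qquad\textrm{where } P:=\cD^\circ/\cD^\circ\mu^\xi(\ker\epsilon).$$

We will use the following results of Ganev, Jordan and Safronov. Let $\zeta$ be a primitive root of unity of odd order $\ell>1$; a subscript $\zeta$ denotes specialization at $q=\zeta$.

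\begin{theorem}[{\cite[Sections 2 and 4]{GJS}}]\label{frob}\
\begin{enumerate}
\item The Poisson bracket induced on $W^\circ$ at $q=1$ is non-degenerate wherever $\mu$ takes values in the big cell. On invariant functions it is a non-zero multiple of the quasi-Hamiltonian bracket.
\item The $\ell$-th powers of the generators generate a central subalgebra $\cO(W)$ of $\cD_\zeta$, on which $U_\zeta$ acts through the quantum Frobenius.
\item The quantum moment maps of $\cD^\circ_\zeta$ and of its edge algebras restrict, on the Frobenius center $\cO(G)\subset U'_\zeta$, to the classical ones.
\item The bracket induced on $\cO(W)\subset\cD_\zeta$ by varying $q$ is a non-zero multiple of that in (1).
\end{enumerate}
\end{theorem}

\subsection{Admissible modules}

\begin{definition}
A $\cD^\circ$-module $M$ with a compatible integrable action of $U$ is \emph{$\xi$-equivariant} if $\mu^\xi(l)m=l\rhd m$ for all $l\in U'$, $m\in M$. Over $\KK$, it is \emph{admissible} if moreover it is finitely generated, and its multiplicity spaces $\Hom_U(V,M)$ are finite dimensional. A \emph{lattice} is a finitely generated, $\xi$-equivariant $\cD^\circ_\cR$-module without $\hbar$-torsion, whose multiplicity spaces are finitely generated over $\cR$.
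\end{definition}

Set $\cA=(\cD^\circ)^U=\cD^U[\delta^{-1}]$. Over $\cR$ or $\KK$, the multiplicity spaces of a finitely generated equivariant left or right $\cD^\circ$-module are finitely generated over $\cA$. This follows from the Noetherian property and complete reducibility, by Hilbert's argument.

\begin{lemma}\label{ham}
The functor $M\mapsto M^U$ is a bijection from the simple admissible modules with $M^U\neq0$ to the finite dimensional irreducible $A^\xi_\dd(Q)$-modules.
\end{lemma}
\begin{proof}
The module $P$ is $\xi$-equivariant, and represents the exact functor $M\mapsto M^U$. So if $M$ is simple, then $M^U$ is simple or zero. Let $F$ be a finite dimensional irreducible module for $A=A^\xi_\dd(Q)$. The multiplicity spaces of $P$ are finitely generated right $A$-modules, so $P\ot_AF$ is admissible. It is generated by its invariants $F$, and hence has a unique simple quotient. This gives the inverse map.
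\end{proof}

\begin{remark}
Nothing is lost by excluding loops. For a loop $e$ at a vertex $i$ with $d_i>0$, the $q$-determinants of $A_e$ and $D_e$ are invertible invariants which commute up to a non-trivial power of $q$. They cannot act on a non-zero finite dimensional space.
\end{remark}

We need the additive counterpart as well. Let $D_\hbar(R)$ be the $\cR$-algebra generated by the functions on $R$ and $\hbar$ times the vector fields. For $u\in\g$, let $u_R$ be the induced vector field. Given a character $\lambda$ of $\g$, a $G$-equivariant module is \emph{$\lambda$-equivariant} if $u$ acts on it as $u_R-\lambda(u)$.

\begin{definition}
$\Add_\lambda(Q,\dd)$ is the category of finitely generated, $\lambda$-equivariant $D(R)_\KK$-modules with finite multiplicities, which have a $D_\hbar(R)$-lattice whose reduction is supported in the nullcone of $W$.
\end{definition}

Tensoring with characters of $G$ shows that this category depends only on $\lambda$ modulo $\ZZ^I$.

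\section{Integrality of admissible modules at $q=1$}\label{sec:int}

In this section we prove:

\begin{theorem}\label{integral}
Every admissible module is obtained from a lattice by extension of scalars.
\end{theorem}

We first choose generators for the invariants which work at $q=1$ and at almost all roots of unity of prime order.

\begin{lemma}\label{gens}
There are invariants $T_1,\dots,T_k\in\cD$, with coefficients in $\QQ(q)$ and regular at $q=1$, which generate $\cD^U$ over $\cR$. For $\zeta$ of sufficiently large prime order $\ell$, they also generate the invariants of $\cD$ over the local ring at $q=\zeta$, and those of $\cD_\zeta$.
\end{lemma}
\begin{proof}
The ring $\ZZ[W]^G$ is finitely generated \cite{Se}, and its reduction modulo $\ell$ is $\mathbb F_\ell[W]^G$ \cite{Do}. Choose homogeneous generators. By complete reducibility, they lift to invariants $T_j$ of the same degrees, regular at $q=1$. These generate over $\cR$, by Nakayama's lemma in each filtered piece.

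For large $\ell$, the $T_j$ are defined over $\ZZ[q]_{(\ell,q-1)}$. Let $\rho_n$ be the dimension of the classical invariants of degree at most $n$, which is the same in all characteristics. There are $\rho_n$ words in the $T_j$, of degree at most $n$, which are linearly independent modulo $(\ell,q-1)$. They are then independent at $q=\zeta$. On the other hand, invariants over $\ZZ_{(\ell)}[\zeta]$ reduce modulo $\zeta-1$ to $G$-invariants in characteristic $\ell$. So the invariants of $\cD_\zeta$ of degree at most $n$ have dimension at most $\rho_n$, and our words are a basis. The same then holds over the local ring.
\end{proof}

\begin{proposition}\label{eigen}
Let $V$ be an irreducible $U$-module. Let $F$ be a finite dimensional $\cA_\KK$-module, on which $\mu^\xi(z)$ acts by the scalar $z|_V$ for each invariant $z\in U'$. Then every word $T$ in $T_1,\dots,T_k,\delta^{-1}$ has eigenvalues of non-negative $\hbar$-adic valuation on $F$.
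\end{proposition}
\begin{proof}
Choose $s=q^{1/m}$ so that $\xi_i\in c_is^\ZZ$ for all $i$. The modules $F$ of a given dimension form an affine variety over $\CC(s)$, on which $\tr T$ is a regular function. If it takes only integral values at the points over $\overline{\CC(s)}$, then its image is finite, and it takes the same values over $\KK$. Since we may replace $T$ by its powers, it suffices to treat modules defined over a finite extension of $\CC(s)$. Restricting scalars, we may assume that $F$ is defined over $\CC(s)$. We must then show that $\tau(s):=\tr(T|F)$ has no pole at $s=1$.

Suppose that $\tau=(s-1)^{-n}\tau_1/\tau_2$, with $n>0$ and with polynomials $\tau_j$ not vanishing at $1$. The coefficients of the $\tau_j$, the numbers $\tau_j(1)^{-1}$ and the $c_i^{\pm1}$ generate a finitely generated ring. For every large prime $\ell$, it lies in a valuation ring $O$ of $\CC$ of residue characteristic $\ell$. Let $s_0$ be a primitive $\ell$-th root of unity, and let $\zeta=s_0^m$. Since $s_0\equiv1$ modulo the maximal ideal of $O$, we have $\tau(s_0)\notin O$.

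For large $\ell$, the matrices of $T_1,\dots,T_k,\delta^{\pm1}$ in a fixed basis of $F$ are regular at $s_0$. By Lemma \ref{gens}, $F$ then specializes to a module $F_\zeta$ over $(\cD^\circ_\zeta)^{U_\zeta}$. We will reach a contradiction by showing that the eigenvalues of $T$ on $F_\zeta$ lie in $O$.

By Theorem \ref{frob}(3), $\delta^\ell$ is the classical product of determinants. So $\cO(W^\circ)^G$ is a central subalgebra of $(\cD^\circ_\zeta)^{U_\zeta}$, and $F_\zeta$ is a sum of its generalized eigenspaces. Let $x\in W^\circ$ be a point with closed orbit representing one of the eigenvalues. We check the hypotheses of Lemma \ref{rigid}.

Let $f,g\in\cO(W^\circ)^G$, and lift them to invariants $\tilde f,\tilde g$ regular at $s_0$, by Lemma \ref{gens}. The element $[\tilde f,\tilde g]/(s-s_0)$ has trace zero on $F$, and it specializes to a non-zero multiple of $\{f,g\}$. So $\{f,g\}$ has trace zero on $F_\zeta$. Altering $f$ so that it vanishes to second order at the other eigenvalues, we find $\{f,g\}(x)=0$.

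Next, let $f$ be a character of $G$. Its image in the Frobenius center of $U'_\zeta$ is the specialization of the Casimir element $z$ of the virtual representation with character $t\mapsto f(t^\ell)$. If $V$ has highest weight $\nu$, then $\mu_q(z)$ acts on $F$ by $f\big((\xi q^{2(\nu+\rho)})^\ell\big)$. By Theorem \ref{frob}(3), all eigenvalues of $\mu_i(x)$ are therefore equal to $\xi_i(s_0)^\ell\in O^\times$. By Lemma \ref{rigid}, we may take $x\in W^\circ(O)$.

Finally, the $O$-form of $\cD^\circ_\zeta$ is free over $O[W^\circ]$, on the ordered monomials with exponents less than $\ell$, and it contains $T$. Let $\mathsf p\in O[W^\circ][t]$ be the characteristic polynomial of left multiplication by $T$. This operator commutes with $U_\zeta$, and the $\ell$-th divided powers in $U_\zeta$ act as connections along the corresponding vector fields on $W^\circ$. Hence the coefficients of $\mathsf p$ are $G$-invariant. Since $\mathsf p(T)=0$, the eigenvalues of $T$ on the eigenspace of $x$ are roots of the monic polynomial $\mathsf p(x)\in O[t]$. They lie in $O$, as claimed.
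\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
An admissible module $M$ is finitely presented, so it is defined over the fraction field of some $\cR$. Let $M_\cR$ be the $\cD^\circ_\cR$-submodule generated by a $U$-stable generating set of finite rank. Each multiplicity space of $M_\cR$ is finitely generated over $\cA_\cR$. The image of $\cA_\cR$ in the endomorphisms of $\Hom_U(V,M)$ is a finitely generated algebra of matrices. By Proposition \ref{eigen}, all words in its generators are integral over $\cR$, so it is a finite $\cR$-module by Shirshov's height theorem. Thus $M_\cR$ is a lattice.
\end{proof}

\section{The degeneration of admissible modules}\label{sec:deg}

In this section we prove the following theorem.

\begin{theorem}\label{local}
Let $\xi=cq^{2r}$, and set $\lambda_\beta=r\cdot\beta$ for $\beta\in\Pi_c$. For any orientation of $Q_c$, there is an equivalence
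$$\Adm_\xi(Q,\dd)\simeq\bigoplus_{\nn\in\NN^{\Pi_c},\ \nn\vdash\dd}\Add_\lambda(Q_c,\nn).$$
On the summand $\nn$, it identifies $\Hom_U(V,-)$ with $\Hom_{\GG^\nn}(V\ot\chi,-)$, for a character $\chi$ of $\GG^\nn$ independent of $V$.
\end{theorem}

\subsection{Linearization of the quantum moment map}

Let $\mathbf U$ be the $\hbar$-adic quantum group, and let $\fm$ be the ideal $(\hbar,\ker\epsilon)$ in the completion of $U'$ at that ideal. Since $L_i\equiv1$ modulo $\hbar$ in $\mathbf U$, we have $\hbar^{-1}\fm\subset\mathbf U$. The following is a form of Drinfeld's rigidity theorem \cite{Dr}; compare \cite[Section 9]{J}.

\begin{lemma}\label{iota}
There is a Lie algebra homomorphism $\iota:\g\to\hbar^{-1}\fm$, which is the identity on the Cartan subalgebra, and which induces an isomorphism $U(\g)[[\hbar]]\cong\mathbf U$ equal to the identity modulo $\hbar$.
\end{lemma}
\begin{proof}
The Lie algebra $\hbar^{-1}\fm$ is complete for the filtration by the ideals $\hbar^{-1}\fm^k$. These have finite codimension, and the first quotient is $\g\oplus\CC$. By Whitehead's lemma we can lift $[\g,\g]$ step by step, equivariantly for the maximal torus. The center is lifted by the elements $\frac1{2\hbar}\log\det_qL_i$. If $h$ is a coroot, then $\iota(h)$ and $h$ commute. On each finite rank module both are diagonalizable with integer eigenvalues, and they agree modulo $\hbar$. Hence $\iota(h)=h$.
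\end{proof}

From now on we regard integrable $\mathbf U$-modules as $G$-modules, by means of $\iota$. Let $x\in\mu^{-1}(c)$ have closed orbit. Let $J\subset\cD^\circ_\cR$ be the preimage of the ideal of $Gx$, and let $\widehat\cD_x$ be the $J$-adic completion. It is a flat quantization of the formal neighborhood of $Gx$. Completion is exact on finitely generated modules, and commutes with reduction modulo $\hbar$; see \cite[Section 2.4]{Lo1}. The map $\mu^\xi$ extends to the completions, and we set
$$\Phi:=\mu^\xi\circ\hbar\iota:\g\to\widehat\cD_x,\qquad\textrm{so that }[\Phi(u),\Phi(u')]=\hbar\,\Phi([u,u']).$$

\begin{lemma}\label{action}
The derivations $\hbar^{-1}\operatorname{ad}\Phi(u)$ integrate to a pro-rational action of $G$ on $\widehat\cD_x$. It agrees with the original action on the maximal torus, and with the classical action on the orbit $Gx$.
\end{lemma}
\begin{proof}
Let $\mathcal I\subset J$ be the ideal generated by $\hbar$ and $\Phi(\g)$. The derivations preserve $\mathcal I$. By \eqref{mom}, they agree modulo $\mathcal I$ with the classical action on $\mu^{-1}(c)$. So they preserve $J$, and they act locally finitely on $\widehat\cD_x/J$ and on $J/(J^2+\mathcal I)$. They also act locally finitely on the image of $\mathcal I$ in $J/J^2$, which is a quotient of $\cO(Gx)\ot(\g\oplus\CC)$. As $J^k/J^{k+1}$ is a quotient of $(J/J^2)^{\ot k}$, the action on each $\widehat\cD_x/J^k$ is locally finite. On the Cartan subalgebra it is the original action, by \eqref{mom} for group-like elements and Lemma \ref{iota}. So it has integral weights, and it integrates to $G$.
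\end{proof}

Thus $\widehat\cD_x$ is a $G$-equivariant quantization with quantum moment map $\Phi$, in the usual additive sense.

\subsection{Completion of lattices}

Call a finitely generated $\widehat\cD_x$-module $\widehat M$ a \emph{complete lattice} if it satisfies three conditions. It has no $\hbar$-torsion. The operators $\hbar^{-1}\Phi(u)$ preserve it, and integrate to an action of $G$ on each $\widehat M/J^k\widehat M$. Each $\Hom_G(V,\widehat M)$ is finitely generated over $\cR$. This notion depends only on the pair $(\widehat\cD_x,\Phi)$.

\begin{lemma}\label{complete}
Completion is an equivalence from the category of lattices to the direct sum, over the closed orbits $Gx\subset\mu^{-1}(c)$, of the categories of complete lattices. It preserves multiplicity spaces.
\end{lemma}
\begin{proof}
Let $M$ be a lattice. Then $\mathcal F=M/\hbar M$ is an equivariant coherent sheaf on $\mu^{-1}(c)$ with finite multiplicities. It is therefore a finite sum of sheaves $\mathcal F_x$, each supported on the points whose orbit closure contains $Gx$. Every associated subvariety of $\mathcal F_x$ contains $Gx$, so $\mathcal F_x$ embeds in its completion along $Gx$, by Krull's theorem. Having finite multiplicities and dense image, it is the space of $G$-finite vectors there. Hence
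$$\Hom_G(V,M)\to\bigoplus_x\Hom_G(V,\widehat M_x)$$
is a map of complete torsion-free $\cR$-modules which is bijective modulo $\hbar$. So it is bijective, and $M$ is the sum of the spaces of $G$-finite vectors in the $\widehat M_x$.

Conversely, let $\widehat M$ be a complete lattice at $x$, and let $M$ be its space of $G$-finite vectors. By \eqref{mom} and the absence of torsion, the action of $\mathbf U$ on $\widehat M$ is compatible with that of $\cD^\circ_\cR$. So $M$ is a $\xi$-equivariant module. Choose finitely many generators of $\widehat M$ in $M$, spanning a $\mathbf U$-submodule. They generate a lattice $M'\subset M$. The map $\widehat{M'}_x\to\widehat M$ is surjective. It is injective on $G$-finite vectors, since by the first paragraph these form a summand of $M'$. So it is an isomorphism, and $M'=M$.
\end{proof}

\subsection{The slice}

Write $x=\bigoplus_jy_j^{\oplus n_j}$, where the $y_j$ are distinct simple representations of dimensions $\beta_j$. The stabilizer of $x$ is $H=\prod_jGL_{n_j}$. Let $Q_x$ be a quiver with $p(\beta_j)$ loops at $j$, and with $-(\beta_j,\beta_k)$ edges joining $j\neq k$. Set $R'=\Mat_\nn(Q_x)$ and $Y=G\times^HR'$.

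For $\lambda\in(\h^*)^H[[\hbar]]$, let $D^\lambda_\hbar(Y)$ be the quantum Hamiltonian reduction of $D_\hbar(G\times R')$ by $H$ at $\lambda$. It quantizes $T^*Y$, and has a quantum moment map for $G$.

\begin{lemma}\label{slice}
For some $\lambda$, the algebra $\widehat\cD_x$ is isomorphic to the completion of $D^\lambda_\hbar(Y)$ along $G/H\subset T^*Y$, compatibly with the moment maps.
\end{lemma}
\begin{proof}
By Theorem \ref{frob}(1) and Lemma \ref{action}, the formal neighborhood $\widehat X$ of $Gx$ is a symplectic Hamiltonian $G$-scheme, whose moment map vanishes on $Gx$. Its symplectic slice $\Sigma$ satisfies $T_xW\cong\Sigma\oplus(\g/\h)^{\oplus2}$ as an $H$-module. It follows that $\Hom(\CC^{n_j},\CC^{n_k})$ occurs in $\Sigma$ with multiplicity $2\delta_{jk}-(\beta_j,\beta_k)$, so that $\Sigma\cong T^*R'$. By the formal equivariant Darboux theorem \cite[Section 5]{Kn}, any such symplectic isomorphism extends to an isomorphism of $\widehat X$ with the formal neighborhood of $G/H$ in $T^*Y$. This proves the lemma modulo $\hbar$.

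The rest is the standard classification of equivariant quantizations, as in \cite{RW}. Write both algebras as invariant star products on $\cO(\widehat X)[[\hbar]]$, which is possible as $G$ is reductive. Suppose that the products agree modulo $\hbar^{k+1}$ and the moment maps modulo $\hbar^k$, where $k\geq1$. By the Hochschild--Kostant--Rosenberg theorem, after an invariant change of variables the next term of the difference of the products is a bivector, that is, a $2$-form $\eta$. Let $\varphi:\g\to\cO(\widehat X)$ be the next term of the difference of the moment maps. Associativity and the moment map equation say that $(\eta,\varphi)$ is a closed equivariant $2$-form. Its class in $H^2_G(\widehat X)=(\h^*)^H$ is $\varphi(x)|_\h$, which we can cancel by changing $\lambda$ in order $\hbar^{k-1}$. Then $(\eta,\varphi)$ is the equivariant differential of an invariant $1$-form. If $v$ is the corresponding vector field, the substitution $1+\hbar^kv$ removes the difference. We conclude by induction on $k$.
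\end{proof}

\subsection{Computation of the parameter}

Write $\lambda=\sum_j\lambda_j\tr_j$, where $\tr_j$ is the trace on $\mathfrak{gl}_{n_j}$.

\begin{lemma}\label{parameter}
We have $\lambda_j\in r\cdot\beta_j+\ZZ$.
\end{lemma}
\begin{proof}
We first treat the case $\xi=1$, $x=0$. Here $H=G$ and $Y=R$, and we claim that $\lambda=0$. Choose the isomorphism of Lemma \ref{slice} so that the coordinates $z$ on $R$ in the model agree to first order with the entries of the $A_e$. The completed polynomial representation is then free over $\CC[[z,\hbar]]$ on the vector $1$. This vector is killed by $\Phi(u)=\hbar u_R-\hbar\lambda(u)$, by our normalization of $\mu_q$. As $\hbar u_R\in z\widehat\cD_0$, reducing modulo $z$ gives $\lambda(u)=0$.

In general, let $\gamma$ be the cocharacter of $H$ which has weight $1$ on $y_j^{\oplus n_j}$ and weight $0$ on the other summands. Moving $x$ in its orbit, we may assume that $K=q^{2\gamma}$ is a product of corner quantum minors of the matrices $L_i$. Thus $K\in U'$, and
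$$\exp(2\Phi(\gamma))=\mu^\xi(K)=\xi^{-n_j\beta_j}\mu_q(K).$$
For an algebra $\mathcal B$ graded by $\gamma$, set $\mathsf C(\mathcal B)=\mathcal B^0/\sum_{k>0}\mathcal B^{-k}\mathcal B^k$, taking the closure of the sum if $\mathcal B$ is complete. Let $\mathcal B_x$ be the completion of $\cD^\circ_\cR$ at the point $x$. By Lemma \ref{slice}, it is a formal Weyl algebra on $\g/\h\oplus R'$, and $\mathsf C(\mathcal B_x)$ is the formal Weyl algebra on the fixed subspace. The weights of $\gamma$ are $0,\pm1$. If $m(Y)$ denotes the number of coordinates of weight $1$ on $\g/\h\oplus R'$, then the vector field of $\gamma$ becomes the scalar $-m(Y)$ in $\mathsf C(\mathcal B_x)$. Hence
\begin{equation}\label{atx}
\mu_q(K)=\xi^{n_j\beta_j}\,q^{-2m(Y)-2n_j\lambda_j}\quad\textrm{in }\mathsf C(\mathcal B_x).
\end{equation}
In the same way, the first paragraph gives $\mu_q(K)=q^{-2m(R)}$ in $\mathsf C(\mathcal B_0)$.

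Modulo $\hbar$, the map $\mathsf C(\cD^\circ_\cR)\to\mathsf C(\mathcal B_0)$ is the inclusion of the functions on the irreducible variety $(W^\circ)^\gamma$ into their completion at $0$. Since the target has no $\hbar$-torsion, the kernel lies in every power of $\hbar$. So $\mu_q(K)=q^{-2m(R)}$ holds in $\mathsf C(\mathcal B_x)$ as well. Comparing with \eqref{atx}, and using $c^{\beta_j}=1$, we obtain
$$n_j\lambda_j=n_j\,r\cdot\beta_j+m(R)-m(Y).$$
Both $m(R)$ and $m(Y)$ are dimensions of sums of copies of the defining representation of $GL_{n_j}$, so they are divisible by $n_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Theorem \ref{integral}, $\Adm_\xi(Q,\dd)$ is obtained from the category of lattices by extending scalars to $\KK$. By Lemma \ref{complete}, it is a direct sum of categories indexed by the closed orbits $Gx$, and each summand depends only on $(\widehat\cD_x,\Phi)$.

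The proof of Lemma \ref{complete} applies equally to $D^\lambda_\hbar(Y)$. By Lemma \ref{slice}, the summand for $x$ is therefore described by the $D^\lambda_\hbar(Y)$-lattices supported over the image of $G/H$ in $T^*Y/\!/G$. Restriction to the fiber $R'\subset Y$ identifies these with the $\lambda$-equivariant $D_\hbar(R')$-lattices supported in the nullcone. The inverse functor is induction from $H$ to $G$, so $\Hom_G(V,-)$ becomes $\Hom_H(V,-)$. The summand is thus $\Add_\lambda(Q_x,\nn)$.

If $Q_x$ has a loop, then the trace of the loop and the dual vector field are $H$-invariant, and generate a Weyl algebra. This algebra has no non-zero finite dimensional modules, so the summand is zero. The remaining $x$ are the sums of rigid simple representations, which correspond to the $\nn\in\NN^{\Pi_c}$ with $\nn\vdash\dd$. For these, $Q_x$ is a full subquiver of $Q_c$. By Lemma \ref{parameter}, tensoring with a character of $H$ brings the parameter to $r\cdot\beta$.
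\end{proof}

\section{Independence of $\Adm_\xi$ on the branch of $\log q$}\label{sec:mon}

\begin{proposition}\label{monodromy}
For $\lambda\in\QQ^I$, there is an equivalence of abelian categories,
$$\Adm_{q^{2\lambda}}(Q,\dd)\simeq\Adm_{e^{2\pi i\lambda}q^{2\lambda}}(Q,\dd),$$
which preserves the dimensions of multiplicity spaces.
\end{proposition}
\begin{proof}
The rule $q^{2r}\mapsto e^{2\pi ir}q^{2r}$ defines an automorphism of the field $\CC(q^\QQ)$, which we extend to $\KK$. It sends $q$ to $-q$. Since $\cD$ and $\mu_q$ are defined over $\QQ(q)$, it carries the admissible modules for $(q,q^{2\lambda})$ to those for $(-q,e^{2\pi i\lambda}q^{2\lambda})$. So it suffices to show that the category does not change when $q$ is replaced by $-q$ and $\xi$ is fixed.

Let $\mathsf R_q$ be the standard $R$-matrix of $\mathfrak{gl}_n$. Then $-\mathsf R_{-q}$ is the twist of $\mathsf R_q$ by the diagonal matrix which acts on $e_a\ot e_b$ by $-1$ if $a<b$, and by $1$ otherwise. So the categories of integrable modules for $U_{-q}(\g)$ and $U_q(\g)$ are monoidally equivalent. Both are graded by $\ZZ^I$, through the center of $G$, and the braidings on objects of degrees $u,u'$ differ by $(-1)^{u\cdot u'}$. In particular the double braiding is unchanged, and so are $U'$ and its action on modules.

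Every term of \eqref{edge} changes sign, so the edge algebras and their moment maps are unchanged. Only the braided tensor product is affected. Grade $\cD$ by $\ZZ^E$, giving $A_e$ and $B_e$ the degrees $e$ and $-e$, and let $\partial:\ZZ^E\to\ZZ^I$ be the boundary map. Then $\cD_{-q}$ is the twist of $\cD_q$ by a bicharacter of $\ZZ^E$, whose commutator is $(k,k')\mapsto(-1)^{\partial k\cdot\partial k'}$. Here we use that $\partial e\cdot\partial e=2$. The bicharacter
$$\kappa(u,u')=(-1)^{\sum_{i<j}u_iu'_j}$$
of $\ZZ^I$ pulls back to one with the same commutator, and hence to a cohomologous one. So $\cD_{-q}$ is isomorphic to the twist of $\cD_q$ by $\kappa$, by a map which is the identity in degree $0\in\ZZ^E$, where the moment map takes its values. Equivariant modules are graded by $\ZZ^I$, and twisting them by $\kappa$ gives the required equivalence.
\end{proof}

\section{Lusztig's sheaves as admissible modules}\label{sec:lus}

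In this section we solve the additive problem with integral parameter. The statement is essentially Lusztig's conjecture on sheaves with nilpotent singular support. It is proven for affine quivers in \cite{He}, and is derived in \cite{We} from an unpublished theorem of Baranovsky and Ginzburg; a general proof is announced in \cite{SS}. We give a short independent argument, which does not assume regularity.

\begin{proposition}\label{lusztig}
For any quiver $Q$ without loops, $\Add_0(Q,\dd)=\Lus(Q,\dd)$.
\end{proposition}
\begin{proof}
A finitely generated equivariant $D(R)$-module has finite multiplicities if and only if its singular support lies in the nullcone, that is, in Lusztig's Lagrangian variety $\Lambda$. In particular it is then holonomic, and has finite length. Lusztig's modules $L_b$ have this property, and their number is $u_\dd:=\dim U(\mathfrak n)_\dd$, where $\mathfrak n\subset\g(Q)$ is the positive part \cite{Lu}. They are defined over $\CC$, and the Rees module of a good filtration is a lattice supported on $\Lambda$. Having such a lattice is stable under extensions. It therefore suffices to show that any list $S_1,\dots,S_k$ of distinct simple modules with finite multiplicities has $k\leq u_\dd$. As $\KK\cong\CC$ abstractly, we may work over $\CC$.

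Choose a large framing $w$, and set $R_w=R\oplus\bigoplus_i\Hom(\CC^{d_i},\CC^{w_i})$. Let $\mu_w$ be the additive moment map of $T^*R_w$. It is flat, with reduced zero fiber \cite{CB}. Let $\theta=\det^{\pm1}$ be the character for which injective framing maps are stable, and let $\mathcal M$ be the Nakajima variety. The modules $\widetilde S_j$, obtained as external products of the $S_j$ with the functions on the framing space, are simple. They have finite multiplicities, and their singular supports contain stable points. So $\gr\widetilde S_j$ defines a non-zero coherent sheaf on $\mathcal M$, and $\theta^N$ occurs in $\widetilde S_j$ for $N\gg0$. As in Lemma \ref{ham}, we obtain $k$ distinct finite dimensional irreducible modules for the quantum Hamiltonian reduction $\mathsf A_N$ of $D(R_w)$ at $N\theta$. Their characters are linearly independent, so $k\leq\dim\mathsf A_N/[\mathsf A_N,\mathsf A_N]$.

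The algebras $\mathsf A_N$ are the fibers of a filtered $\CC[t]$-algebra $\mathsf A$, whose associated graded algebra for the Bernstein filtration is $\mathsf B=\CC[\mu_w^{-1}(\CC\theta)]^G$. The graded $\CC[t]$-module $\mathsf B/\{\mathsf B,\mathsf B\}$ surjects onto $\gr(\mathsf A/[\mathsf A,\mathsf A])$. Its fiber at $t=0$ is finite dimensional by \cite{ES}, because the affine quiver variety has finitely many symplectic leaves. So it is finitely generated. Its rank is the dimension of its fiber at $t=1$. This fiber is the zeroth Poisson homology of the smooth affine symplectic variety $\mu_w^{-1}(\theta)/G$, which is its cohomology in degree $\dim_\CC\mathcal M$.

That variety is diffeomorphic to $\mathcal M$. By \cite[Theorem 10.16]{Na}, the rank is thus a weight multiplicity in a highest weight $\g(Q)$-module, and is at most $u_\dd$. So $\mathsf A/[\mathsf A,\mathsf A]$ is a finitely generated $\CC[t]$-module of rank at most $u_\dd$. All but finitely many of its fibers have dimension at most $u_\dd$, and taking $N$ large gives $k\leq u_\dd$.
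\end{proof}

\section{Finite dimensional representations as canonical basis vectors}\label{sec:fin}

We can now follow the diagram \eqref{plan}.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{local}, $\Adm_\xi(Q,\dd)$ is the sum of the categories $\Add_\lambda(Q_c,\nn')$, over $\nn'\vdash\dd$. We apply the same theorem to the finite subquiver of $Q_c$ supporting $\nn'$, with parameter $q^{2\lambda}$. The classical limit of this parameter is $1$, so the simple roots are the coordinate vectors, and there is a single summand. Together with Proposition \ref{monodromy}, this gives
$$\Add_\lambda(Q_c,\nn')\simeq\Adm_{q^{2\lambda}}(Q_c,\nn')\simeq\Adm_{e^{2\pi i\lambda}q^{2\lambda}}(Q_c,\nn').$$
We apply Theorem \ref{local} a third time, to the last category. By \eqref{stages}, the new quiver is $Q_\xi$. The new parameter is $\lambda\cdot\beta$, where $\beta$ runs over roots of $Q_c$ with $e^{2\pi i\lambda\cdot\beta}=1$, so it is integral. By Proposition \ref{lusztig}, we obtain the sum of the categories $\Lus(Q_\xi,\nn)$ over $\nn\vdash\nn'$.

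Each $\nn\vdash\dd$ arises from exactly one $\nn'$, which proves the equivalence. At every step, multiplicities are computed by restricting along $\GG^\nn\subset\GG^{\nn'}\subset\GG^\dd$ and tensoring with a character. This proves the formula for multiplicities.
\end{proof}

Corollary \ref{classif} follows from Theorem \ref{main} and Lemma \ref{ham}.

\begin{proof}[Proof of Theorem \ref{count}]
Set $\widetilde\dd=(\dd,1)$ and $\widetilde\xi=(\xi,\xi^{-\dd})$. Let $\theta$ be the character $\prod_{i\in I}\det_i$, extended to $\GG^{\widetilde\dd}$ so as to be trivial on the scalars. The scalars act trivially on $\widetilde\xi$-equivariant modules, since $\widetilde\xi^{\widetilde\dd}=1$. Tensoring with $\theta^{-N}$ changes the parameter from $\xi$ to $q^{2N}\xi$. By Lemma \ref{ham} and Theorem \ref{main}, we must count the pairs $(\nn,b)$ for $\widetilde Q_{\widetilde\xi}$ such that $\theta^N\chi_\nn$ occurs in $L_b$.

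Each $\nn\vdash\widetilde\dd$ involves exactly one simple root of the form $\beta_0=\alpha_\infty+u$, with $u\in\NN^I$, and has $n_{\beta_0}=1$. Its other simple roots lie in $\Pi_\xi$. So $\nn$ is a framed dimension vector for $Q_\xi$, with framing
$$-(\beta_0,\beta)=\langle\omega-u,\beta^\vee\rangle.$$
The restriction of $\theta$ to $\GG^\nn$ involves a positive power of the determinant at each $\beta\in\Pi_\xi$, so it is one of Nakajima's two standard stability conditions. For $N\gg0$, therefore, $\theta^N\chi_\nn$ occurs in $L_b$ if and only if the singular support of $L_b$ contains a stable point.

The components $\Lambda_b$ of $\Lambda$ are also indexed by the canonical basis. Such a component is stable if and only if $\varepsilon_\beta(b)=0$ for all $\beta\in\Pi_\xi$, where $\varepsilon_\beta$ is the generic multiplicity of the vertex $\beta$ in the socle, or in the top for the opposite stability. By \cite[Theorem 6.2.2]{KS}, the singular support of $L_b$ contains $\Lambda_b$, and its other components have no smaller values of any $\varepsilon_\beta$. So we are counting stable components. By \cite[Theorem 10.16]{Na}, their number is the multiplicity of $\omega-u-\sum_{\beta\in\Pi_\xi}n_\beta\beta$ in the irreducible $\g(Q_\xi)$-module $L(\omega-u)$, the weights being graded by $\NN^{\Pi_\xi}$.

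Next we determine which $\beta_0$ occur. A real root $\beta_0=\alpha_\infty+u$ satisfies $(\beta_0,u)=w\cdot u$. If $u\neq0$, this is positive, as roots have connected support, so a simple reflection of $Q$ lowers $\beta_0$. Hence these real roots form the orbit of $\alpha_\infty$ under the Weyl group of $Q$, and $\beta_0\mapsto\omega-u$ identifies them with the extremal weights of $L_\omega$. The condition $\widetilde\xi^{\beta_0}\in q^{2\ZZ}$ is automatic when $\dd-u\in\NN\Pi_\xi$. The same argument, applied to the quiver $\widetilde Q_{\widetilde\xi}$, shows that such a $\beta_0$ is simple if and only if $(\beta_0,\beta)\leq0$ for all $\beta\in\Pi_\xi$. This means that $\omega-u$ is dominant for $\fa$.

Finally, each extremal weight is conjugate to an $\fa$-dominant one under the Weyl group of $\fa$. An $\fa$-dominant extremal vector of weight $\omega-u$ generates an integrable highest weight module for the derived algebra of $\g(Q_\xi)$. This module is $L(\omega-u)$, by \cite[Section 9.10 and Corollary 10.4]{Ka}. These irreducible $\fa$-modules have distinct highest weights, so their sum $L^\fa_\omega$ is direct. Summing over $\nn$ gives the theorem.
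\end{proof}

\begin{example}\label{E8}
Let $Q$ be of type $E_8$, let $\omega$ be the highest root, and take $\dd=\omega$. Then $\widetilde Q$ is the affine $E_8$ quiver, and $\widetilde\dd$ is its minimal imaginary root. The module $L_\omega$ is the adjoint representation, and the zero weight space of $L^\fa_\omega$ is spanned by the coroots of $\Delta_\xi$. So the number in Theorem \ref{count} is the rank of $\Delta_\xi$.

The $E_8$ lattice has a homomorphism $(\phi_1,\phi_2)$ onto $(\ZZ/3)^2$ whose kernel is a root lattice of type $4A_2$. Lift $\phi_1$ and $\phi_2$ to $\ZZ$, and set
$$\xi^\beta=e^{2\pi i\phi_1(\beta)/3}\,q^{2\phi_2(\beta)/3}.$$
Then $\Delta_\xi$ has type $4A_2$, and we obtain eight irreducible representations, two from each copy of $A_2$. This root system is not the centralizer of any single semisimple element of $E_8$. It is therefore not the system of integral roots for any additive parameter.
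\end{example}

\end{document}
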